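\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\one}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{The Riemann problem for the nonlinear Hartree equation of infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An infinite quantum gas occupies two different translation-invariant equilibria on the two sides of an interface, and evolves by the Hartree equation with repulsive contact interaction. We determine its large scale behavior with no smallness assumption on the jump, the coupling, or the data near the interface. The density along the rays $x=\xi t$ converges weakly to a self-similar profile. The profile is given by a two-phase obstacle problem in the complex plane, posed on the ranges of the two dispersion functions. Where the resulting free domain is simply connected, the state converges locally, in an averaged sense, to a new homogeneous steady state, whose momentum distribution is read off from a conformal map. This happens on all rays for the expansion into vacuum at any coupling, for small jumps, and for weak coupling.
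\end{abstract}

\section{Introduction}

We consider the Hartree equation with repulsive contact interaction
\begin{equation}\label{Hartree}
i\partial_t\gamma=[-\partial_x^2+2\rho,\gamma],\qquad \gamma|_{t=0}=\gamma_0 .
\end{equation}
The unknown $\gamma(t)$ is a nonnegative bounded operator on $L^2(\RR)$ with kernel $\gamma(t,x,y)$. Its density and current are
\[
\rho(t,x)=\gamma(t,x,x),\qquad j(t,x)=2\Im(\partial_x\gamma)(t,x,x),
\]
and $\partial_t\rho+\partial_xj=0$. A coupling constant $g>0$ is reduced to $2$ on multiplying $\gamma$ by $g/2$. Equation \eqref{Hartree} also governs planar states in every dimension. Indeed, if a solution on $\RR^d$ has a kernel of the form $\gamma(t,x_1,y_1,x'-y')$, then $\gamma(t,x_1,y_1,0)$ solves \eqref{Hartree} and has the same density. Each Fourier multiplier $f(D)$, $D=-i\partial_x$, is a steady state. The steady state $F(-\Delta)$ on $\RR^d$ corresponds to the marginal $f(p)=(2\pi)^{1-d}\int F(p^2+|p'|^2)\,dp'$.

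The dynamics near such states was first studied by Lewin and Sabin \cite{LS1,LS2}. Scattering under a Penrose condition was then obtained in \cite{CHP,CS,BHS}, among other works. You \cite{You} gave a criterion for the Penrose--Lindhard stability in terms of the marginal and proved optimal phase mixing estimates in dimensions $d\ge3$. More recent results treat an exchange term \cite{NY} and the semiclassical limit \cite{Smith}. On the line, \eqref{Hartree} is also known as the Alber equation \cite{AAPS}. These stability results concern a small, spatially decaying perturbation of one equilibrium, and the gas returns to that equilibrium.

In this paper the gas starts from \emph{two} equilibria, $f_-(D)$ on the left and $f_+(D)$ on the right. They may have different temperatures and densities, and one may be the vacuum. The question is which state phase mixing then selects, and what current flows. Without interaction, particles of momentum $p$ travel with velocity $2p$, and the state on the ray $x=\xi t$ is
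\begin{equation}\label{free}
f_-\one_{2p>\xi}+f_+\one_{2p<\xi}.
\end{equation}
With interaction, the mean field does not decay, and its force is of order $1/t$ in a region of length $t$. This is not integrable in time however small the jump is, so one cannot perturb around the free dynamics as in \cite{You}.

Steady states between two reservoirs have been constructed for free fermions \cite{AP}, and for fermions that interact weakly inside a finite sample \cite{CMP,CM}. For integrable systems that interact everywhere, the Riemann problem is the basic problem of generalized hydrodynamics \cite{CDY,BCDF}. Hydrodynamic limits of that kind have been proved for hard rods \cite{BDS}, the box-ball system \cite{CrS} and the Toda lattice \cite{AN}. Step-like data for scalar integrable equations have been treated by inverse scattering, see for instance \cite{Kh,Jen}. The self-similar expansion of a collisionless gas into vacuum goes back, on a formal level, to \cite{GPP}. We know of no earlier result on the Riemann problem for a Hartree gas that interacts in all of space.

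Our approach rests on the operator $L=D+iK$, where $K$ is the lower triangular part of $\gamma$. It is the Lax operator of Manakov \cite{Man} with infinitely many components, as in Zakharov \cite{Zak}, written in scalar form. It is not self-adjoint, and for step-like data its spectrum fills two-dimensional regions. We do not solve an inverse problem. We study instead the exponential growth rate of the Jost solutions along rays, and show that it solves an obstacle problem with a comparison principle. Obstacle problems in dispersive limits originate with Lax and Levermore \cite{LL}, and our use of subharmonic limits follows the theory of general orthogonal polynomials \cite{ST}. The key estimate bounds a curvature of the kind introduced by Cowen and Douglas \cite{CD}.

\subsection{Equilibria and initial data}\label{sec:hyp}

Let $\Pi=\{\Im z<0\}$. For $0\le f\in L^1(\RR)$, set
\[
\check f(s)=\frac1{2\pi}\int e^{ips}f(p)\,dp,\qquad
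\Lambda_f(z)=z+\frac1{2\pi}\int\frac{f(p)}{z-p}\,dp\quad(z\in\Pi).
\]
Thus $f(D)$ has kernel $\check f(x-y)$. Write $\Lambda_\pm=\Lambda_{f_\pm}$, $\Omega_\pm=\Lambda_\pm(\Pi)$ and $\Omega=\Omega_-\cup\Omega_+$. Fix smooth functions $\chi_\pm\geq 0$ with $\chi_-+\chi_+=1$ and $\chi_\pm=1$ on $\{\pm x\ge1\}$. We assume, for some $\sigma>0$:
\begin{enumerate}
\item[\textbf{(H1)}] $f_\pm\ge0$, and $\check f_\pm$ and all their derivatives are $O(e^{-\sigma|s|})$.
\item[\textbf{(H2)}] $\displaystyle\inf_{z\in\Pi,\ k\in\RR\setminus\{0\}}\Big|\frac{\Lambda_\pm(z+k)-\Lambda_\pm(z)}{k}\Big|>0$.
\item[\textbf{(H3)}] $\Omega_-\cap\Omega_+$ is connected.
\item[\textbf{(H4)}] $\gamma_0\ge0$, and $\gamma_0(x,y)-\sum_\pm\chi_\pm(x)\check f_\pm(x-y)$ and all its derivatives are $O(e^{-\sigma(|x|+|y|)})$.
\end{enumerate}
The quotient in (H2) is the Lindhard dielectric function, so (H2) is the Penrose--Lindhard condition of \cite{You}. Conditions (H1)--(H3) hold at every coupling for any two states chosen among the vacuum and the marginals of Fermi--Dirac, Boltzmann and Bose--Einstein distributions at positive temperature (with negative chemical potential in the last case); see Lemma \ref{lem:thermal}. An example for (H4) is $\sum_\pm\chi_\pm f_\pm(D)\chi_\pm$, plus any smooth, exponentially localized nonnegative operator.

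\subsection{Main results}

Let $\kappa_0(\lambda)=\max(-\Im\lambda,0)$. Given $\xi\in\RR$, the \emph{obstacle problem} asks for a continuous function $h:\CC\to\RR$ such that
\begin{enumerate}
\item[\textbf{(O1)}] $h\le0$ outside $\Omega_+$, and $h\ge0$ outside $\Omega_-$;
\item[\textbf{(O2)}] $h$ is subharmonic in $\Omega_-$ and superharmonic in $\Omega_+$;
\item[\textbf{(O3)}] $h$ is harmonic in $\{h\ne0\}$;
\item[\textbf{(O4)}] $h(\lambda)=(\xi-2\Re\lambda)\kappa_0(\lambda)+o(|\lambda|)$ as $|\lambda|\to\infty$.
\end{enumerate}

\begin{theorem}\label{thm:main}
Assume {\rm(H1)--(H4)}. Then \eqref{Hartree} has a unique solution with $\gamma-\gamma_0\in C^\infty(\RR;\mathcal S(\RR^2))$, and all derivatives of its kernel are bounded on $\RR^3$. For each $\xi$, the obstacle problem has a unique solution $h_\xi$. The limit
\[
m(\xi)=\lim_{y\to+\infty}y\,\big(h_\xi(-iy)-\xi y\big)
\]
exists and is Lipschitz in $\xi$. As $t\to+\infty$,
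\begin{equation}\label{main1}
\rho(t,\xi t)\rightharpoonup m'(\xi)\quad\text{weakly-$*$ in }L^\infty(\RR_\xi),
\end{equation}
and for every $\xi$ the mean current through the ray satisfies
\begin{equation}\label{main2}
\frac1t\int_0^t(j-\xi\rho)(s,\xi s)\,ds\longrightarrow-m(\xi).
\end{equation}
\end{theorem}

The limits depend only on $f_-$ and $f_+$. In particular, $-m(0)$ is the exact steady current between the two reservoirs. To describe the state itself, define the \emph{free domain}
\[
\Omega_\xi=(\Omega_-\cap\Omega_+)\cup\{h_\xi\ne0\}.
\]
It is a connected open set with $\Pi\subset\Omega_\xi\subset\Omega$ (Lemma \ref{lem:comp}).

\begin{theorem}\label{thm:local}
Assume {\rm(H1)--(H4)}. Let $I$ be a bounded interval such that $\Omega_\xi$ is simply connected for all $\xi\in I$. For $\xi\in I$ there is a unique $0\le f_\xi\in L^1\cap L^\infty$ such that $\Lambda_{f_\xi}$ maps $\Pi$ conformally onto $\Omega_\xi$. For all $R$ and $n$,
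\[
\lim_{T\to\infty}\frac1T\int_0^T\!\!\int_I\big\|\gamma(t,\xi t+x,\xi t+y)-\check f_\xi(x-y)\big\|_{C^n_{x,y}([-R,R]^2)}\,d\xi\,dt=0 .
\]
\end{theorem}

Thus $f_\xi=2\Im\Lambda_{f_\xi}|_\RR$ is the interacting counterpart of \eqref{free}.

\begin{theorem}\label{thm:rare}
The domain $\Omega_\xi$ is simply connected for every $\xi\in\RR$ in each of the following cases.
\begin{enumerate}
\item[(a)] $f_+=0$, and $f_->0$ satisfies {\rm(H1)} and {\rm(H2)}. Then $\Omega_\xi=\Omega_-\setminus(-\infty,b]$, where $b$ is the unique real number for which the normalized conformal map onto this slit domain sends $\xi/2$ to the tip $b$.
\item[(b)] $f_\pm$ satisfy {\rm(H1)}, and $\int e^{\sigma|s|/2}|\check f_\pm-\check f|\,ds\le\varepsilon(f,\sigma)$ for some $f$ satisfying {\rm(H1)} and {\rm(H2)}. In this case {\rm(H2)} and {\rm(H3)} hold automatically.
\end{enumerate}
\end{theorem}

Case (b) with $f=0$ covers any two equilibria at weak coupling. In both cases the wave is built from slit domains. Let $z_\xi=\Lambda_{f_\xi}^{-1}$. Formally differentiating the identities of Lemma \ref{lem:sc} gives $(z_\xi-\xi/2)\,\partial_\xi z_\xi=-m''(\xi)$, which is Loewner's equation driven by the ray velocity. The relation between Loewner's equation and simple waves of the Vlasov--Benney equation is due to Gibbons and Tsarev \cite{GT}.

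We record what is not proved. The method uses the contact interaction and the planar symmetry, and it gives no rate. Theorem \ref{thm:local} is averaged over times and rays. If $\Omega_\xi$ is multiply connected, we expect the oscillations of a dispersive shock, but we prove only Theorem \ref{thm:main} there.

\subsection{Outline of the paper}

Section \ref{sec:linear} treats the dispersion function, its Green function, and the comparison principle. In Section \ref{sec:lax} we construct the solution and its Jost functions. Section \ref{sec:nonlinear} contains the nonlinear estimates and the proof of Theorem \ref{thm:main}. Theorem \ref{thm:local} is proved in Section \ref{sec:local}, and Theorem \ref{thm:rare} in Appendix \ref{sec:app}.

\subsection{Notations}

We write $\la x\ra=(1+|x|^2)^{1/2}$. Inner products are linear in the second entry, $\|\cdot\|$ is the $L^2$ norm or the operator norm, and $\one_{<x}$ is the indicator of $(-\infty,x)$. We use the following classical facts.
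\begin{itemize}
\item A locally bounded sequence of subharmonic functions has a subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function $h$. If $h(\lambda_0)<0$, that subsequence is eventually bounded above by a negative constant near $\lambda_0$ \cite[Theorem 4.1.9]{Hor}.
\item A subharmonic function whose restriction to the support of its Laplacian is finite and continuous is itself continuous \cite[Theorem 3.1.3]{Ran}.
\item Normalized conformal maps onto increasing domains converge to a conformal map onto the union. A conformal map onto a domain with locally connected boundary extends continuously to the boundary \cite[Chapters 1 and 2]{Pom}.
\end{itemize}

\section{Linear estimates}\label{sec:linear}

\subsection{Dispersion relation}

Let $\Gamma_\pm=\Lambda_\pm(\RR)$ and $z_\pm=\Lambda_\pm^{-1}$. Set $\kappa_\pm=-\Im z_\pm$ on $\Omega_\pm$ and $\kappa_\pm=0$ elsewhere.

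\begin{lemma}\label{lem:disp}
There is $0<\delta\le\sigma/10$ such that $\Lambda_\pm$ extend to bi-Lipschitz conformal maps on $\{\Im z\le3\delta\}$. The set $\Omega_\pm$ is the Jordan domain below $\Gamma_\pm$ and contains $\Pi$. The functions $\kappa_\pm$ are continuous, and for every $n$,
\begin{equation}\label{thin}
|\kappa_\pm-\kappa_0|\lesssim\la\lambda\ra^{-1}\ \text{ on }\CC,\qquad
\Im\lambda+\kappa_\pm(\lambda)\lesssim\la\lambda\ra^{-n}\ \text{ on }\Omega_\pm\setminus\Pi .
\end{equation}
\end{lemma}

\begin{proof}
We drop the index. The function
\begin{equation}\label{Lam}
\Lambda(z)=z+i\int_0^\infty\check f(s)e^{-izs}\,ds
\end{equation}
is analytic for $\Im z<\sigma$. Both $\Lambda-z$ and $\Lambda'-1$ are $O(\la z\ra^{-1})$ for $\Im z\le\sigma/2$, and $\Im\Lambda=f/2\ge0$ on $\RR$. By (H2), $\Lambda$ is an injective immersion on $\RR$. This is the only use of (H2). By the argument principle, $\Lambda$ is injective on $\overline\Pi$ and maps $\Pi$ onto the domain below $\Gamma$.

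The quotient $(\Lambda(z)-\Lambda(w))/(z-w)$ has no zero on $\overline\Pi\times\overline\Pi$ and tends to $1$ at infinity. It is therefore bounded below for $\Im z,\Im w\le3\delta$. Finally, $\Re\Lambda'\ge1/2$ for large $|\Re z|$. Hence $2\Im\Lambda(p-i\kappa)\le f(p)-\kappa$ for large $|p|$, and \eqref{thin} follows.
\end{proof}

We fix $Y>0$ with $\overline\Omega\subset\{\Im\lambda<Y\}$.

\begin{lemma}\label{lem:thermal}
Suppose that each of $f_\pm$ satisfies {\rm(H1)} and is either zero, or even with $f_\pm'<0$ on $(0,\infty)$. Then {\rm(H2)} and {\rm(H3)} hold.
\end{lemma}

\begin{proof}
Let $f\neq0$ be one of them. The function
\[
\Re\Lambda(p)=p+\frac1{2\pi}\int_0^\infty\frac{f(p-u)-f(p+u)}u\,du
\]
is odd and is at least $p$ for $p>0$. Since $\Im\Lambda=f/2$, the map $\Lambda$ is an injective immersion on $\RR$, and the previous proof gives (H2). Every horizontal line meets $\Omega_\pm$ in an interval, possibly empty, that is symmetric about $i\RR$. The same is then true of $\Omega_-\cap\Omega_+$. This set meets $i\RR$ in a half-line, so it is connected.
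\end{proof}

\subsection{Green function}

By \eqref{Lam}, $\Lambda_\pm(D)=D+iK_\pm$, where $K_\pm$ is the convolution with $\one_{s>0}\check f_\pm(s)$. Let $g^\pm_\lambda$ be the fundamental solution of $\Lambda_\pm(D)-\lambda$ supported in $[0,\infty)$. It is the inverse Fourier--Laplace transform of $1/(\Lambda_\pm(\zeta)-\lambda)$. Subtract $1/(\zeta-i\sigma)$, to make the integral converge absolutely, and move the contour upwards. For $s\ge0$ this gives
\begin{equation}\label{green}
g^\pm_\lambda(s)=\frac{ie^{izs}}{\Lambda_\pm'(z)}+O(e^{-2\delta s})\qquad\text{if }\lambda=\Lambda_\pm(z),\ \Im z<\delta,
\end{equation}
and $g_\lambda^\pm$ decays exponentially if $\lambda\notin\overline{\Omega_\pm}$. In all cases $|g_\lambda^\pm(s)|\lesssim e^{\kappa_\pm(\lambda)s}$. These bounds are locally uniform in $\lambda$.

\subsection{Comparison principle and conformal maps}

\begin{lemma}\label{lem:comp}
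Let $h$ and $h'$ solve the obstacle problem with parameters $\xi\le\xi'$. Then $h'-h$ is subharmonic on $\CC$, and
\[
0\le h'-h\le(\xi'-\xi)(Y-\Im\lambda)_+ .
\]
In particular the solution is unique, and $(\Omega_-\cap\Omega_+)\cup\{h\ne0\}$ is connected. The same holds if $\Omega_\pm$ are replaced by any domains between $\Pi$ and $\Omega$ with connected intersection.
\end{lemma}

\begin{proof}
Let $u,v$ be $h,h'$ in either order. We claim that $(u-v)_+$ is subharmonic. Consider a point where $u>v$. By (O1) it lies in $\Omega$, and there are three cases.
\begin{itemize}
\item In $\Omega_-\cap\Omega_+$, both functions are harmonic.
\item In $\Omega_-\setminus\Omega_+$ we have $v<u\le0$. So $v$ is harmonic and $u$ is subharmonic nearby.
\item In $\Omega_+\setminus\Omega_-$ we have $u>v\ge0$. So $u$ is harmonic and $v$ is superharmonic nearby.
\end{itemize}
This proves the claim. Both functions vanish for $\Im\lambda\ge Y$, so (O4) and the Phragm\'en--Lindel\"of principle in $\{\Im\lambda<Y\}$ give the two inequalities. If a component $O$ of $\{h\ne0\}$ missed $\Pi$, then $|h|\one_O$ would be subharmonic and $o(|\lambda|)$. It would vanish by the same principle.
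\end{proof}

\begin{lemma}\label{lem:conf}
Let $G$ be a simply connected domain with $\Pi\subset G\subset\Omega$. There is a unique $0\le f\in L^1\cap L^\infty$ such that $\Lambda_f$ maps $\Pi$ conformally onto $G$. The inverse map $z_G$ satisfies, uniformly in $G$,
\begin{equation}\label{confest}
0\le\Im(\lambda-z_G)\lesssim\la\lambda\ra^{-1},\qquad |\lambda-z_G|\,|\Im z_G|\lesssim1,\qquad |\lambda-z_G|\lesssim1\ \text{ on }\Pi .
\end{equation}
Consequently the function
\[
h^G_\xi=(\xi-2\Re z_G)\,|\Im z_G|=\Re(i\xi z_G-iz_G^2)\quad\text{on }G,
\]
extended by zero, equals $(\xi-2\Re\lambda)\kappa_0+O(1)$.
\end{lemma}

\begin{proof}
Let $G_n$ be the component of $G\cap(\Pi\cup\{|\lambda|<n\})$ that contains $\Pi$. It is simply connected and agrees with $\Pi$ near infinity. By reflection, there is a conformal map $\Lambda_n:\Pi\to G_n$ with $\Lambda_n=z+\rho_n/z+O(z^{-2})$.

Put $w(\lambda)=\Im(\lambda-iY-i)^{-1}$. By \eqref{thin}, $0\le\Im\lambda\le Cw(\lambda)$ on $\partial G_n$. The maximum principle gives $0\le\Im(\Lambda_n-z)\le Cw\circ\Lambda_n$. Hence $\Lambda_n=\Lambda_{f_n}$ with $0\le f_n\le2Y$ and $\frac1{2\pi}\int f_n=\rho_n\le C$. A weak-$*$ limit $f$ of the $f_n$ gives a map onto $\bigcup G_n=G$, and the first two bounds in \eqref{confest} hold. Moreover,
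\begin{equation}\label{ImLam}
\Im\Lambda_f(z)=|\Im z|\Big(\frac1{2\pi}\int\frac{f(p)}{|z-p|^2}\,dp-1\Big),
\end{equation}
so the third bound follows from the Cauchy--Schwarz inequality. Uniqueness holds because an automorphism of $\Pi$ that equals $z+o(1)$ at $-i\infty$ is the identity. For the last assertion, \eqref{confest} gives $|\Im z_G|=\kappa_0+O(\la\lambda\ra^{-1})$ and $h^G_\xi=(\xi-2\Re\lambda)|\Im z_G|+O(1)$ on $G$.
\end{proof}

\section{Hartree dynamics with step-like data}\label{sec:lax}

\subsection{The Lax operator and uniform bounds}

Let $H=-\partial_x^2+2\rho$, let $U(t)$ be its unitary propagator from time $0$, and define
\[
L=D+iK,\qquad Ku(x)=\int_{-\infty}^x\gamma(t,x,y)u(y)\,dy .
\]
Then $L-L^*=i\gamma$. Differentiating the kernel $\one_{y<x}\gamma$ gives $[H,K]=i\partial_tK-2\rho'$, while $[H,D]=2i\rho'$. Hence
\begin{equation}\label{lax}
i\partial_tL=[H,L].
\end{equation}
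Since $u'=iLu+Ku$ and $\partial_x\la\one_{<x}u,\gamma\one_{<x}u\ra=2\Re(\bar uKu)$, every $u\in H^1(-\infty,x)$ satisfies
\begin{equation}\label{agmon}
|u(x)|^2=\la\one_{<x}u,\gamma\one_{<x}u\ra-2\Im\int_{-\infty}^x\bar u\,Lu .
\end{equation}

\begin{proposition}\label{prop:global}
Equation \eqref{Hartree} has a unique solution with $\gamma-\gamma_0\in C^\infty(\RR;\mathcal S(\RR^2))$. It satisfies $\gamma(t)=U(t)\gamma_0U(t)^*$ and $L(t)=U(t)L_0U(t)^*$, where $L_0=L(0)$. All derivatives of $\gamma(t,x,y)$ are bounded on $\RR^3$, and $\|\gamma(t,x,\cdot)\|$ is bounded.
\end{proposition}

\begin{proof}
\emph{Local theory.} The difference $Q=\gamma-\gamma_0$ solves
\begin{equation}\label{Q}
i\partial_tQ=[H(0)+2\rho_Q,Q]+2[\rho_Q,\gamma_0]+[H(0),\gamma_0],
\end{equation}
and the last term has a Schwartz kernel by (H4). Let $X^n=(H^n\otimes H^1)\cap(H^1\otimes H^n)$. The free flow is isometric on $X^n$. The one-dimensional Sobolev and product inequalities give
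\[
\|\rho_Q\|_{H^n}\lesssim\|Q\|_{X^n},\qquad\|[V,\gamma_0]\|_{X^n}\lesssim\|V\|_{H^n},
\]
\[
\|[V,Q]\|_{X^n}\lesssim\min\big(\|V\|_{H^n}\|Q\|_{X^1}+\|V\|_{H^1}\|Q\|_{X^n},\ \|V\|_{W^{n,\infty}}\|Q\|_{X^n}\big).
\]
So there is a unique maximal solution in $X^1$. It stays in every $X^n$, and it is global if $\rho$ stays bounded in $W^{1,\infty}$.

Next multiply \eqref{Q} by a bounded approximation of $\la x\ra^m$. The commutator with $\partial_x^2$ loses one derivative and gains one power of $\la x\ra$. The other terms are controlled by the same weighted norm. By induction on $m$, $\la x\ra^mQ\in X^n$ for all $m,n$. Since $Q$ is self-adjoint, $Q\in\mathcal S(\RR^2)$. The two conjugation formulas follow from \eqref{Hartree} and \eqref{lax}.

\emph{Uniform bounds.} The norms $\|L^j\gamma L^{*l}\|$ are finite and independent of $t$. We claim that, uniformly in $t$,
\begin{equation}\label{sob}
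\|\partial^nu\|_\infty\le C_n\sum_{j\le n+1}\|L^ju\|,\qquad u\in H^\infty .
\end{equation}
For $n=0$ this follows from \eqref{agmon}. Suppose it holds up to order $n$. Applying it to $u=\gamma L^{*l}v$ and using duality, we bound $\|L^l\partial_y^j\gamma(\cdot,y)\|$ for $j\le n$ and all $l$, uniformly in $y$. Applying it again to $u=\partial_y^j\gamma(\cdot,y)$, we bound $\partial_x^i\partial_y^j\gamma$ pointwise for $i,j\le n$. Now
\[
\partial^{n+1}u=i\partial^nLu+\int_{-\infty}^x\partial_x^n\gamma(x,y)u(y)\,dy+\sum_{j<n}\partial^{n-1-j}\big((\partial_x^j\gamma)(x,x)u(x)\big),
\]
which gives \eqref{sob} at order $n+1$. The spatial bounds are proved, and time derivatives are bounded by the equation.
\end{proof}

\subsection{Jost solutions}

Let $\rho_-=\check f_-(0)$.

\begin{lemma}\label{lem:jost}
For $\lambda\in\Omega_-$ and $z=z_-(\lambda)$, there is a smooth function $\psi(t,x,\lambda)$ with
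\[
L\psi=\lambda\psi,\qquad i\partial_t\psi=H\psi,\qquad
\psi=e^{izx-it(z^2+2\rho_-)}(1+o(1))\quad\text{as }x\to-\infty .
\]
It is analytic in $\lambda$ with values in $L^2(-\infty,x)$. Every solution of $Lu=\lambda u$ in $L^2(-\infty,x)$ is a multiple of $\psi$.
\end{lemma}

\begin{proof}
We solve $\psi_1=e^{izx}-ig^-_\lambda*(K-K_-)\psi_1$. For the unknown $e^{-izx}\psi_1$, this is a Volterra equation. For $y\le x\le X$ its kernel is bounded by
\[
C\int_y^x|\gamma(t,x',y)-\check f_-(x'-y)|\,dx'\le C_{n,X}\la y\ra^{-n},
\]
locally uniformly in $(t,\lambda)$. So it has a unique solution that is bounded on left half-lines. This solution is analytic in $\lambda$ and smooth in $(t,x)$. The function $e^{-izx}\psi_1-1$ and its derivatives decay rapidly at $-\infty$.

By \eqref{lax}, $v=(i\partial_t-H+z^2+2\rho_-)\psi_1$ solves $Lv=\lambda v$, and $e^{-izx}v$ decays rapidly at $-\infty$. Thus $v$ solves the homogeneous Volterra equation, and $v=0$. We take $\psi=e^{-it(z^2+2\rho_-)}\psi_1$.

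For the last assertion, write $\Lambda_-(\zeta)-\lambda=\mathcal D(\zeta)(\zeta-z)$. By Lemma \ref{lem:disp}, $\mathcal D$ and $1/\mathcal D$ are bounded and analytic on $\Pi$. So $\mathcal D(D)$ and its inverse are convolutions with distributions supported in $[0,\infty)$, and they act boundedly on $L^2(-\infty,-R)$. If $u(-R)=0$, it follows that on this half-line
\[
\|u\|\le|\Im z|^{-1}\|(D-z)u\|\le C\|(\Lambda_-(D)-\lambda)u\|,
\]
with $C$ independent of $R$. The norm of $K-K_-$ on $L^2(-\infty,-R)$ tends to zero as $R\to\infty$. Hence, for large $R$, a solution of $Lu=\lambda u$ is determined on $(-\infty,-R)$ by $u(-R)$. It is then determined further to the right by the Volterra equation $u'=i\lambda u+Ku$.
\end{proof}

The behavior at $+\infty$ is needed only at time zero. From (H1) and (H4),
\begin{equation}\label{R}
R_\pm(x,y):=\check f_\pm(x-y)\chi_\pm(y)-\chi_\pm(x)\gamma_0(x,y)=O(e^{-\sigma(|x|+|y|)}).
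\end{equation}

\begin{lemma}\label{lem:right}
Let $\lambda\in\Omega_-$ and $\psi_0=\psi(0,\cdot,\lambda)$.
\begin{enumerate}
\item[(a)] $|\psi_0(x)|\le C_\lambda e^{\kappa_+(\lambda)x}$ for $x\ge0$.
\item[(b)] If $\lambda\notin\overline{\Omega_+}$, then $\psi_0\in L^2$ and $\psi(t)=U(t)\psi_0$.
\item[(c)] There is a function $a$, analytic near $\Omega_-\cap\overline{\Omega_+}$, whose zeros in that set form a set $\mathcal E$ with no accumulation point in $\Omega_-$. Uniformly for $\lambda$ near any point of $\Omega_-\cap\Gamma_+$,
\[
\psi_0(x)=a(\lambda)\one_{x>0}e^{iz_+(\lambda)x}+O(e^{-c|x|}),\qquad c>0.
\]
\item[(d)] If $\lambda\notin\mathcal E$, then $L_0^*-\bar\lambda$ is injective on $H^1(\RR)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $u$ be smooth and exponentially decaying at $-\infty$, with $(L_0-\lambda)u=F\in C_c^\infty$. Then $\chi_+u=g^+_\lambda*E$, where
\[
E=\chi_+F-i\chi_+'u+i\int_{-\infty}^xR_+(x,y)u(y)\,dy
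\]
is supported in $[-1,\infty)$ and satisfies
\[
|E(x)|\lesssim e^{-\sigma x}\Big(1+\int_{-1}^xe^{-\sigma y}|u(y)|\,dy\Big).
\]
Gronwall's lemma, applied to $\sup_{-1\le y\le x}e^{-\kappa_+y}|u(y)|$, gives $u=O(e^{\kappa_+x})$ at $+\infty$. This proves (a).

If $\lambda\notin\overline{\Omega_+}$, then $E$ and $g_\lambda^+$ decay exponentially, and so does $u$. In particular $\psi_0\in L^2$, and $\psi_0\in H^\infty$ by the equation. The function $U(t)\psi_0$ is an eigenfunction of $L(t)$, so it equals $c(t)\psi(t)$ by Lemma \ref{lem:jost}. Both solve the same Schr\"odinger equation, so $c=1$. This proves (b).

Now let $\lambda=\Lambda_+(z)$ with $\Im z<\delta$, and set $a[u]=i\Lambda_+'(z)^{-1}\int e^{-izy}E(y)\,dy$. Suppose $u=O(e^{bx})$ with $0\le b\le\kappa_+$. Then $E=O(e^{(b-\sigma)x})$, and \eqref{green} gives
\[
u-a[u]e^{izx}=O\big(e^{(b-\sigma/2)x}+e^{-2\delta x}\big)\qquad(x\to+\infty).
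\]
If $a[u]=0$, finitely many iterations show that $u$ decays exponentially. The function $a(\lambda)=a[\psi_0]$ is analytic, and the expansion in (c) follows. It has no zero in $\Pi$, since $\Im L_0\ge0$ excludes eigenvalues there. By (H3), $\Omega_-\cap\overline{\Omega_+}$ is connected. So the zeros of $a$ in this set are isolated, which proves (c).

For (d), take $F\in C_c^\infty$ and solve $(L_0-\lambda)u=F$ with $u=0$ to the left of the support of $F$. If $\lambda\notin\overline{\Omega_+}$, then $u\in H^1$. Otherwise $u-a[u]\psi_0/a(\lambda)\in H^1$. So $L_0-\lambda$ has dense range.
\end{proof}

\paragraph{Reflection.} The kernel $\gamma(t,-x,-y)$ is again a solution, with end states $f_+(-p)$ on the left and $f_-(-p)$ on the right. Its domains are the images of $\Omega_+$ and $\Omega_-$ under $\lambda\mapsto-\bar\lambda$. Its Lax operator is $-L^*$ conjugated by $x\mapsto-x$. Lemma \ref{lem:jost} therefore provides, for $\lambda\in\Omega_+$, a function $\phi(t,x,\lambda)$ that decays at $+\infty$ and solves $L^*\phi=\bar\lambda\phi$ and $i\partial_t\phi=H\phi$. Each statement about $\psi$ has a mirror statement about $\phi$.

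\section{Nonlinear estimates}\label{sec:nonlinear}

Define
\[
N(t,x,\lambda)=\int_{-\infty}^x|\psi(t,y,\lambda)|^2dy\quad(\lambda\in\Omega_-),\qquad
\widetilde N(t,x,\lambda)=\int_x^\infty|\phi(t,y,\lambda)|^2dy\quad(\lambda\in\Omega_+).
\]
We write $\eta=\xi-2\Re\lambda$. The central result is the following.

\begin{proposition}\label{prop:limit}
For each $\xi$ the obstacle problem has a solution $h_\xi$. As $t\to\infty$ and $x/t\to\xi$,
\[
\frac1{2t}\log N\to h_\xi\ \text{ in }L^1_{\rm loc}(\Omega_-),\qquad
-\frac1{2t}\log\widetilde N\to h_\xi\ \text{ in }L^1_{\rm loc}(\Omega_+).
\]
Moreover,
\begin{gather}
-|\eta|\kappa_--C\sqrt{\kappa_-}\le h_\xi\le|\eta|\kappa_++C\sqrt{\kappa_+},\label{sandwich}\\
|h_\xi-\eta\kappa_0|\le C\la\xi\ra\la\lambda\ra^{1/2}.\label{growth}
\end{gather}
\end{proposition}

\subsection{Growth of the Jost solutions}\label{sec:growth}

Identity \eqref{agmon} gives
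\begin{equation}\label{Nx}
\nu:=\partial_x\log N=\frac{|\psi|^2}N\in\big[-2\Im\lambda,\ -2\Im\lambda+\|\gamma_0\|\big].
\end{equation}
The Schr\"odinger equation gives $\partial_tN=-2\Im(\bar\psi\psi')$. Here $\psi'=i\lambda\psi+K\psi$, and $|K\psi|\le C\sqrt N$ by Proposition \ref{prop:global}. Hence, with $C$ independent of $(t,x,\lambda)$,
\begin{equation}\label{HJ}
\big|(\partial_t+2\Re\lambda\,\partial_x)\log N\big|\le C\sqrt\nu .
\end{equation}
In particular, $\log N$ is Lipschitz in $(t,x)$, locally uniformly in $\lambda$. It is also subharmonic in $\lambda$, being twice the logarithm of the norm of an analytic function. So every sequence with $t_n\to\infty$ and $x_n/t_n\to\xi$ has a subsequence along which $\frac1{2t_n}\log N(t_n,x_n,\cdot)$ converges in $L^1_{\rm loc}(\Omega_-)$ and a.e. The limit $h^-$ is locally bounded and subharmonic.

\begin{lemma}\label{lem:bounds}
The function $h^-$ satisfies \eqref{sandwich} and \eqref{growth} on $\Omega_-$.
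\end{lemma}

\begin{proof}
By the Lipschitz bound we may take $x_n=\xi t_n$. By Lemmas \ref{lem:jost} and \ref{lem:right}(a) and by \eqref{Nx}, as $|x|\to\infty$,
\begin{equation}\label{N0}
\tfrac12\log N(0,x)=\kappa_-x+o(|x|)\ \ (x<0),\qquad
\kappa_0x-o(x)\le\tfrac12\log N(0,x)\le\kappa_+x+o(x)\ \ (x>0).
\end{equation}
For $c>0$ we have $c\nu-C\sqrt\nu\ge-C^2/4c$. Integrating \eqref{HJ} along the lines of speed $2\Re\lambda\pm c$ therefore gives
\[
\log N(0,(\eta-c)t)-\frac{C^2t}{4c}\le\log N(t,\xi t)\le\log N(0,(\eta+c)t)+\frac{C^2t}{4c}.
\]
Use \eqref{N0} and the monotonicity of $N$ in $x$, and optimize in $c$. This gives \eqref{sandwich} a.e.

Integrating along the line of speed $2\Re\lambda$ and using \eqref{Nx}, we get
\[
|\log N(t,\xi t)-\log N(0,\eta t)|\le Ct\la\lambda\ra^{1/2}.
\]
With \eqref{N0} and \eqref{thin}, this gives \eqref{growth} a.e. Both estimates hold everywhere, because $h^-$ is the limit of its means over small discs.
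\end{proof}

\subsection{The curvature estimate}

The next result uses the conservation of the spectrum in a quantitative way.

\begin{proposition}\label{prop:curv}
Let $(t_n,x_n)$ be any sequence and $\lambda_0\in\Omega_-\setminus\mathcal E$. If $\lambda_0\in\Gamma_+$, assume that $N(t_n,x_n,\cdot)\to0$ uniformly near $\lambda_0$. Then $\Delta_\lambda\log N(t_n,x_n,\cdot)$ is bounded on a neighborhood of $\lambda_0$, uniformly for large $n$.
\end{proposition}

\begin{proof}
Define
\[
s(t,x,\lambda)=\inf\big\{\|(L(t)^*-\bar\lambda)u\|:\ u\in H^1,\ \|u\|=1,\ \operatorname{supp}u\subset(-\infty,x]\big\}.
\]

\emph{Step 1: $0\le\Delta_\lambda\log N\le4/s^2$.} We work in $L^2(-\infty,x)$. Note that $L^*$ preserves supports in $(-\infty,x]$. The functional $(L^*-\bar\lambda)u\mapsto\la\psi,u\ra$ has norm at most $\sqrt N/s$. It is therefore represented by some $w$ with
\[
(L-\lambda)w=\psi\ \text{ on }(-\infty,x),\qquad\|w\|\le\sqrt N/s .
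\]
Also $(L-\lambda)\partial_\lambda\psi=\psi$. By Lemma \ref{lem:jost}, $\partial_\lambda\psi-w\in\CC\psi$. Thus
\[
\Delta_\lambda\log N=\frac{4\operatorname{dist}(\partial_\lambda\psi,\CC\psi)^2}{N}\le\frac{4\|w\|^2}N\le\frac4{s^2}.
\]
Since $s$ is $1$-Lipschitz in $\lambda$, it remains to show that $\liminf s(t_n,x_n,\lambda_0)>0$.

\emph{Step 2: a Weyl sequence at time zero.} Suppose this fails. Along a subsequence there are then unit vectors $u_n$ such that $U(t_n)u_n$ is supported in $(-\infty,x_n]$ and $(L_0^*-\bar\lambda_0)u_n\to0$. They are bounded in $H^1$. By Lemma \ref{lem:right}(d), they tend to zero weakly in $H^1$, hence locally uniformly.

By \eqref{R}, the operators $\Lambda_\pm(D)^*\chi_\pm-\chi_\pm L_0^*$ are compact from $H^1$ to $L^2$. Therefore
\[
(\Lambda_\pm(D)^*-\bar\lambda_0)\chi_\pm u_n\to0 .
\]
Since $\lambda_0\notin\Gamma_-$, this gives $\chi_-u_n\to0$. If $\lambda_0\notin\Gamma_+$, then also $\chi_+u_n\to0$, a contradiction. So $\lambda_0=\Lambda_+(p_0)$ with $p_0\in\RR$. The functions $v_n=\one_{x>0}u_n$ then satisfy $\|v_n\|\to1$, and $\widehat v_n\to0$ in $L^2$ outside every neighborhood of $p_0$.

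\emph{Step 3: testing against eigenfunctions.} Let $z$ range over a small upper half-disc centered at $p_0$, and let $\lambda=\Lambda_+(z)$. Then $\lambda\in\Omega_-\setminus\overline{\Omega_+}$. By Lemma \ref{lem:right}(b) and the support condition,
\[
|\la u_n,\psi(0,\cdot,\lambda)\ra|=|\la U(t_n)u_n,\psi(t_n,\cdot,\lambda)\ra|\le N(t_n,x_n,\lambda)^{1/2}\to0
\]
uniformly in $z$. Insert the expansion of Lemma \ref{lem:right}(c). The remainder contributes $o(1)$ uniformly, and $a(\lambda_0)\ne0$. Hence $\int_0^\infty\bar u_ne^{izx}dx\to0$ uniformly on the half-disc. Letting $\Im z\downarrow0$, we find that $\widehat v_n\to0$ in $L^\infty$ near $p_0$. This contradicts $\|v_n\|\to1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:limit}}

Let $h^-$ be a subsequential limit as in Section \ref{sec:growth}. By \eqref{sandwich}, $h^-\le0$ outside $\Omega_+$. So the set
\[
Z=\{\lambda\in\Omega_-\cap\Gamma_+:\ h^-(\lambda)=0\}
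\]
is closed in $\Omega_-$. Near any other point of $\Omega_-\cap\Gamma_+$, the functions $N(t_n,x_n,\cdot)$ tend to zero uniformly. Dividing the bound of Proposition \ref{prop:curv} by $2t_n$, we see that $h^-$ is harmonic in $\Omega_-\setminus(Z\cup\mathcal E)$. The points of $\mathcal E\setminus Z$ are removable, since $h^-$ is locally bounded. Thus $\Delta h^-$ is supported in $Z$, where $h^-=0$. It follows that $h^-$ is continuous.

Along a further subsequence, $-\frac1{2t_n}\log\widetilde N$ converges to a function $h^+$. By reflection, $h^+$ is continuous and superharmonic on $\Omega_+$, it satisfies \eqref{sandwich} and \eqref{growth}, and it is harmonic off its zeros on $\Gamma_-$.

We show that $h^-=h^+$ on $\Omega_-\cap\Omega_+$. Let
\[
W=\bar\phi\psi+B,\qquad B(t,x)=\int_x^\infty\!\!\int_{-\infty}^x\bar\phi(y)\gamma(y,y')\psi(y')\,dy'\,dy .
\]
Put $\alpha=K\psi=\psi'-i\lambda\psi$ and $\beta=\overline{K^*\phi}=-\bar\phi'-i\lambda\bar\phi$. Then
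\[
\partial_xB=\psi\beta-\bar\phi\alpha=-\partial_x(\bar\phi\psi).
\]
In $i\partial_tB$ the potential terms cancel, and integration by parts leaves
\[
i\partial_tB=\bar\phi\alpha'-\bar\phi'\alpha+\psi\beta'-\psi'\beta=\bar\phi\psi''-\bar\phi''\psi=-i\partial_t(\bar\phi\psi).
\]
So $W$ is independent of $(t,x)$. Let $\Im\lambda<-\|\gamma_0\|$. Then $|B|\le|\Im\lambda|(N\widetilde N)^{1/2}$, and \eqref{Nx} and its mirror image give
\begin{equation}\label{wronsk}
|\Im\lambda|\,(N\widetilde N)^{1/2}\le|W|\le4|\Im\lambda|\,(N\widetilde N)^{1/2}.
\end{equation}
Hence $\log N+\log\widetilde N$ is bounded in $(t,x)$, and $h^-=h^+$ for such $\lambda$. Both functions are harmonic on the connected set $\Omega_-\cap\Omega_+$, so they agree on all of it.

Define $h=h^\pm$ on $\Omega_\pm$ and $h=0$ elsewhere. By \eqref{sandwich}, $h$ is continuous on $\CC$ and satisfies (O1). Properties (O2) and (O3) were shown above, and (O4) follows from \eqref{growth}. By Lemma \ref{lem:comp}, $h$ does not depend on the subsequence. \qed

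\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proofmain}

It remains to recover $\rho$ and $j$ from $h_\xi$. For $\lambda\in\Pi$, \eqref{Nx} shows that $\psi$ has no zero and that $\log|\psi|-\frac12\log N$ is bounded in $(t,x)$. Since $\log|\psi|$ is harmonic in $\lambda$, the convergence in Proposition \ref{prop:limit} is locally uniform on $\Pi$.

Let $r=K\psi/\psi$. Then $\psi'/\psi=i\lambda+r$ and $|r|\le C|\Im\lambda|^{-1/2}$. Expressing $\psi(x-s)/\psi(x)$ through $r$, we obtain
\begin{equation}\label{riccati}
r(x)=\int_0^\infty\gamma(t,x,x-s)\exp\Big(-i\lambda s-\int_{x-s}^xr\Big)\,ds .
\end{equation}
Take $\lambda=-iy$ with $y$ large. Then \eqref{riccati} first gives $r=O(1/y)$. By Taylor's formula and Proposition \ref{prop:global}, it then gives, uniformly in $(t,x)$,
\begin{equation}\label{rexp}
r=\frac\rho y+O(y^{-2}),\qquad\Im r=\frac j{2y^2}+O(y^{-3}).
\end{equation}
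Therefore
\[
\partial_x\log|\psi|=y+\frac\rho y+O(y^{-2}),\qquad
\tfrac12\partial_t\log N=-\nu\Im r=-\frac jy+O(y^{-2}).
\]
Let $M(t,x)$ be defined by $\partial_xM=\rho$, $\partial_tM=-j$ and $M(0,0)=0$. Integrate first in $t$ along $x=0$, and then in $x$. This gives
\[
\tfrac12\log N(t,x,-iy)=xy+\frac{M(t,x)}y+O\Big(\frac{t+|x|}{y^2}\Big)+O_y(1).
\]
Hence
\[
\limsup_{t\to\infty}\Big|\frac{M(t,\xi t)}t-y\big(h_\xi(-iy)-\xi y\big)\Big|\le\frac{C\la\xi\ra}y .
\]
So the limit $m(\xi)$ exists, and $M(t,\xi t)/t\to m(\xi)$. This is \eqref{main2}. The $\xi$-derivative of $M(t,\xi t)/t$ is the bounded function $\rho(t,\xi t)$. So $m$ is Lipschitz and \eqref{main1} holds. \qed

\section{Local equilibrium}\label{sec:local}

In this section $\xi\in I$. Lemma \ref{lem:conf} provides $f_\xi$. We write $\Lambda=\Lambda_{f_\xi}$ and $z_\xi=\Lambda^{-1}$.

\subsection{The simply connected solution}

\begin{lemma}\label{lem:sc}
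On $\Omega_\xi$ we have $h_\xi=\Re(i\xi z_\xi-iz_\xi^2)$. For a.e. $\xi\in I$ we also have $\partial_\xi h_\xi=-\Im z_\xi$ there.
\end{lemma}

\begin{proof}
By \eqref{sandwich} and \eqref{thin}, $h_\xi(\lambda)\to0$ as $\lambda\to\infty$ outside $\Pi$. Consider the harmonic function
\[
u(z)=h_\xi(\Lambda(z))-\Re(i\xi z-iz^2),\qquad z\in\Pi .
\]
As $z$ tends to a real point, $\Lambda(z)$ clusters on $\partial\Omega_\xi$, where $h_\xi=0$, or at infinity outside $\Pi$, by \eqref{confest}. So $u$ vanishes continuously on $\RR$. By \eqref{growth} and Lemma \ref{lem:conf}, $u=O(\la z\ra^{1/2})$. Reflection and Liouville's theorem give $u=0$.

Let $q_\epsilon=(h_{\xi+\epsilon}-h_\xi)/\epsilon$. By Lemma \ref{lem:comp} and \eqref{Nx}, $q_\epsilon$ is continuous and subharmonic, and $\kappa_0\le q_\epsilon\le Y-\Im\lambda$ on $\Omega$. On a given compact subset of $\Omega_\xi$ it is harmonic for small $|\epsilon|$. For a.e. $\xi$, it converges on a countable dense subset of $\Pi$ as $\epsilon\to0$. It then converges on $\Omega_\xi$ to a harmonic function $q$.

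The functions $v_\epsilon=q_\epsilon\circ\Lambda+\Im z$ are subharmonic and uniformly bounded on $\Pi$, by \eqref{confest}. For a.e. $p\in\RR$, the nontangential limit $\Lambda(p)\in\partial\Omega_\xi$ exists, and $h_\xi(\Lambda(p))=0$. Let $S=\{p:\Lambda(p)\in\Omega_+\}$. There are two cases.
\begin{itemize}
\item If $p\notin S$, then (O1) and monotonicity in $\xi$ give $q_\epsilon(\Lambda(p))=0$ for $\epsilon>0$.
\item If $p\in S$, then $\Lambda(p)\notin\Omega_-$, and likewise $q_\epsilon(\Lambda(p))=0$ for $\epsilon<0$.
\end{itemize}
So the bounded harmonic function $v=q\circ\Lambda+\Im z$ is dominated by a multiple of the Poisson integral of $\one_S$, and also by a multiple of that of $\one_{\RR\setminus S}$. Its boundary values are therefore nonpositive a.e. They are nonnegative since $v\ge\Im z$. Hence $v=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

For $\lambda\in\Pi$, set $\zeta=D\psi/\psi=\lambda-ir$. Let $\zeta_T(t,x)=\zeta(Tt,Tx)$ and $\rho_T(t,x)=\rho(Tt,Tx)$. We work on the open cone $\mathcal C$ of points with $t>0$ and $\xi=x/t$ in the interior of $I$. Weak limits are weak-$*$ limits in $L^\infty(\mathcal C)$ as $T\to\infty$.

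\emph{Step 1: the density converges strongly.} We have $T^{-1}\log|\psi(Tt,Tx)|\to t\,h_{x/t}$ locally uniformly. Also
\[
\partial_x\log|\psi|=-\Im\zeta,\qquad\partial_t\log|\psi|=\Im\zeta^2-\partial_x\Re\zeta .
\]
The last term tends to zero in distributions after rescaling, since $\zeta$ is bounded. So Lemma \ref{lem:sc} gives
\[
\Im\zeta_T\rightharpoonup\Im z_\xi,\qquad\Im\zeta_T^2\rightharpoonup h_\xi-\xi\partial_\xi h_\xi=\Im z_\xi^2 .
\]
Fix a real $\varphi\in C_c^\infty(\mathcal C)$. The functions $\iint\varphi(\zeta_T-z_\xi)$ are analytic and locally bounded in $\lambda\in\Pi$. Their imaginary parts tend to zero, and they are $O(1/y)$ at $\lambda=-iy$, uniformly in $T$. Hence they tend to zero, that is, $\zeta_T\rightharpoonup z_\xi$.

It follows that $\iint\varphi(\zeta_T-z_\xi)^2$ has imaginary part tending to zero. By the same argument it tends to zero. Now \eqref{rexp} gives $\zeta_T(-iy)=-iy-i\rho_T/y+O(y^{-2})$. The weak limit $z_\xi$ has the same expansion, with $m'(\xi)$ in place of $\rho_T$. Therefore
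\[
\limsup_{T\to\infty}\Big|\iint\varphi\,(\rho_T-m'(\xi))^2\Big|\le\frac Cy
\]
for all large $y$. Thus $\rho_T\to m'(x/t)$ in $L^2_{\rm loc}(\mathcal C)$.

\emph{Step 2: local limits are homogeneous.} Take any sequence $T_n\to\infty$. Translations are continuous in $L^2$. So Step 1 provides a subsequence along which, for a.e. $(t,x)\in\mathcal C$, the translate of $\rho$ by $(t_n,x_n)=(T_nt,T_nx)$ tends to a constant in $L^1_{\rm loc}(\RR^2)$.

Fix such a point. Let $\gamma_*$ be any limit point in $C^\infty_{\rm loc}(\RR^3)$ of $\gamma(t_n+\cdot,x_n+\cdot,x_n+\cdot)$. Limit points exist by Proposition \ref{prop:global}. The density of $\gamma_*$ is constant, so the bounded function $F(t,x,s)=\gamma_*(t,x+s/2,x-s/2)$ solves
\[
i\partial_tF=-2\partial_x\partial_sF .
\]
Its Fourier transform in $(t,x)$ solves $\omega\widetilde F=2ik\,\partial_s\widetilde F$. On $\{k\ne0\}$ this is an ordinary differential equation in $s$, with zero data at $s=0$. So $\widetilde F$ is supported in $\{k=0\}$. Being bounded, $F$ is independent of $x$, and then of $t$. We write $\gamma_*=\gamma_*(x-y)$.

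Choose $y_0>\|\gamma_0\|$ so large that, for $\Im\lambda<-y_0$, we have $|r|\le1$ and \eqref{riccati} is a contraction on the unit ball of $L^\infty$. By dominated convergence in \eqref{riccati}, the translates $r(t_n,x_n+\cdot)$ converge pointwise to the unique fixed point associated with $\gamma_*$. This fixed point is constant in $x$. Thus $\zeta(t_n,x_n+\cdot,\lambda)\to\zeta_*(\lambda)$, where $\zeta_*$ is analytic and
\begin{equation}\label{zstar}
\lambda=\zeta_*+i\int_0^\infty\gamma_*(s)e^{-i\zeta_*s}\,ds\qquad(\Im\lambda<-y_0).
\end{equation}

\emph{Step 3: $-\Im\zeta_*\ge-\Im z_\xi$.} Choose $\ell_n\to\infty$ so slowly that $\ell_n=o(t_n)$ and the means of $\zeta(t_n,\cdot,\lambda)$ over $[x_n,x_n+\ell_n]$ tend to $\zeta_*(\lambda)$. Define
\[
q_n^-=\frac1{2\ell_n}\log\frac{N(t_n,x_n+\ell_n)}{N(t_n,x_n)},\qquad
q_n^+=-\frac1{2\ell_n}\log\frac{\widetilde N(t_n,x_n+\ell_n)}{\widetilde N(t_n,x_n)} .
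\]
By \eqref{Nx}, these functions lie between $\kappa_0$ and $-\Im\lambda+\|\gamma_0\|/2$.

At points of $\Omega_\xi\cap\Omega_-\cap\Gamma_+$ we have $h_\xi<0$. So Propositions \ref{prop:limit} and \ref{prop:curv} give $\Delta q_n^-=O(1/\ell_n)$ locally in $(\Omega_\xi\cap\Omega_-)\setminus\mathcal E$. Any weak limit $q^-$ is therefore harmonic on $\Omega_\xi\cap\Omega_-$, the points of $\mathcal E$ being removable. Likewise $q^+$ is harmonic on $\Omega_\xi\cap\Omega_+$.

For $\Im\lambda<-y_0$, both limits equal $-\Im\zeta_*$, by \eqref{Nx} and \eqref{wronsk}. By (H3) they glue to a nonnegative harmonic function $q$ on $\Omega_\xi$. The function $q\circ\Lambda+\Im z$ is bounded and harmonic on $\Pi$, and it is at least $\Im z$. Hence it is nonnegative, which is the claim.

\emph{Step 4: conclusion.} Fix $\lambda_*$ with $\Im\lambda_*<-y_0$, and let
\[
a_n=\Im z_\xi(\lambda_*)-\Im\zeta_{T_n}(\lambda_*).
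\]
This sequence is bounded. It tends to zero weakly by Step 1, and $\liminf a_n\ge0$ a.e. by Step 3. So $a_n\to0$ in $L^1_{\rm loc}(\mathcal C)$, and a.e. along a further subsequence.

At such a point, for every limit $\gamma_*$, the nonnegative harmonic function $\Im z_\xi-\Im\zeta_*$ vanishes at $\lambda_*$. It therefore vanishes identically. Comparing at $-i\infty$ gives $\zeta_*=z_\xi$. By \eqref{zstar} and \eqref{Lam}, $\gamma_*$ and $\check f_\xi$ have the same Laplace transform, so they agree for $s\ge0$. They agree for all $s$ by Hermitian symmetry.

Thus the translates of $\gamma$ converge to $\check f_\xi(x-y)$ in $C^\infty_{\rm loc}$, for a.e. point of $\mathcal C$. The sequence $T_n$ was arbitrary, so the theorem follows by bounded convergence. \qed

\appendix
\section{Proof of Theorem \ref{thm:rare}}\label{sec:app}

For domains $G_\pm$ between $\Pi$ and $\Omega$, let $P(G_-,G_+;\xi)$ denote the obstacle problem with $\Omega_\pm$ replaced by $G_\pm$. The map $h(\lambda)\mapsto-h(-\bar\lambda)$ exchanges the roles of the two domains, reflects them, and changes $\xi$ to $-\xi$.

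\paragraph{Lenses.} Consider case (b), and take $\delta$ from Lemma \ref{lem:disp} applied to $f$. The functions $\Lambda_\pm-\Lambda_f$ and their derivatives are uniformly small on $\{\Im z\le3\delta\}$. So $\Lambda_\pm$ are bi-Lipschitz there, which gives (H2). The maps $z_\pm\circ\Lambda_\mp$ are defined on $\{\Im z<2\delta\}$ and are $C^1$-close to the identity near $\RR$. Hence $z_\pm(\Omega_\mp)$ is the region below the graph of a real analytic function. This gives (H3).

If $\Gamma_-=\Gamma_+$, there is nothing to prove. Otherwise the curves meet in a discrete sequence of points $\lambda_j$, ordered from left to right. We add the points $\mp\infty$ if the sequence has a first or a last term, or is empty. The set $\Omega\setminus(\Omega_-\cap\Omega_+)$ is a union of \emph{lenses} $B_j$. The lens $B_j$ lies between $\lambda_{j-1}$ and $\lambda_j$ and includes its open lower arc $A_j$. Let $G_j$ be the domain below the curve that follows $\Gamma_+$ up to $\lambda_j$ and $\Gamma_-$ afterwards. The domains $G_{j-1}$ and $G_j$ differ exactly by $B_j$.

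Suppose $B_j\subset\Omega_-$, so that $G_{j-1}=G_j\cup B_j$. The other case is its mirror image. In the coordinate $z_+$, the arc $A_j$ is a real interval, and the complex conjugate of the interior of $B_j$ lies in the image of $\Omega_-\cap\Omega_+\subset G_j$. By Schwarz reflection, $z_{G_j}$ extends to a conformal map $w$ on $G_{j-1}$, with $\Im w-\Im\lambda$ bounded. It maps $A_j$ onto an interval $(\alpha,\beta)$, and the interior of $B_j$ onto a Jordan domain in the upper half-plane standing on this interval.

In case (a) there is one lens, its lower arc is $\RR$, and the same holds with $w(\lambda)=\lambda$.

\paragraph{One lens.} For $\alpha<b<\beta$, let $A^b=w^{-1}((\alpha,b])$ and $G^b=G_{j-1}\setminus A^b$. Let $\Theta=w\circ z_{G^b}^{-1}$. The function $\Im(\Theta-z)$ is bounded, and $\Theta(\Pi)\supset\Pi$. So there is a bounded function $g\ge0$, $g\not\equiv0$, with
\begin{equation}\label{Theta}
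\Im\Theta(z)=|\Im z|\Big(\int\frac{g(p)}{|z-p|^2}\,dp-1\Big),\qquad\Theta'(z)=1-\int\frac{g(p)}{(z-p)^2}\,dp .
\end{equation}
By the boundary correspondence there are numbers $c<p_*$ with the following properties. The map $\Theta$ increases from $-\infty$ to $b$ on $(-\infty,c]$, and decreases from $b$ to $\alpha$ on $[c,p_*)$. Thus $g=0$ on $(-\infty,p_*)$ and $\Theta'(c)=0$. We claim that
\[
h^{j,b}:=h^{G^b}_{2c}=2(c-\Re z)|\Im z|,\qquad z=z_{G^b},
\]
solves $P(G_{j-1},G_j;2c)$. It is continuous because $\partial G^b$ is locally connected. It is harmonic on $G^b$, and it satisfies (O4) by Lemma \ref{lem:conf}. Two points remain.

\emph{Sign.} If $\Re z\le c$, then $\int g/|z-p|^2<\int g/(c-p)^2=1$, so $\Im\Theta(z)<0$. Hence $h^{j,b}<0$ on $B_j\setminus A^b$.

\emph{Subharmonicity across the slit.} A point of the slit other than the tip has two preimages $p_1<c<p_2<p_*$. In the coordinate $w$, the sum of the two inward normal derivatives of $h^{j,b}$ is
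\[
2\Big(\frac{|c-p_1|}{|\Theta'(p_1)|}-\frac{|c-p_2|}{|\Theta'(p_2)|}\Big).
\]
By \eqref{Theta}, $\Theta'$ is decreasing and concave on $(-\infty,p_*)$. So $|\Theta'(p)|/|p-c|$ is increasing there, and the sum is nonnegative. The tip is removable by continuity. The claim follows.

\paragraph{End states.} For finite $\lambda_j$, put $\xi_j=2z_{G_j}(\lambda_j)$ and $u_j=h^{G_j}_{\xi_j}$.

If $\xi\ge\xi_j=2\beta$, then $h^{G_j}_\xi$ solves $P(G_{j-1},G_j;\xi)$, since its inward normal derivative on $A_j$ is nonnegative.

If $\xi\le\xi_{j-1}$, then $h^{G_{j-1}}_\xi$ solves the same problem. Indeed, \eqref{Theta} holds for $\Theta=w\circ z_{G_{j-1}}^{-1}$, which is real and increasing on $(-\infty,\xi_{j-1}/2)$. So $g$ vanishes there, and $\int g/(p-\xi_{j-1}/2)^2\le1$. As above, $2\Re z_{G_{j-1}}>\xi_{j-1}$ on $B_j$, which gives the required sign.

The function $h^{j,b}$ differs from all these solutions, because on the analytic arc $A_j$ it vanishes exactly on $A^b$. By Lemma \ref{lem:comp}, $\xi_{j-1}<2c<\xi_j$ and
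\begin{equation}\label{chain}
u_{j-1}\le h^{j,b}\le u_j,
\end{equation}
whenever the terms are defined. By symmetry the same holds for lenses in $\Omega_+$, where the slit starts from the right end of $A_j$.

\paragraph{Gluing.} We check that $h=h^{j,b}$ solves $P(\Omega_-,\Omega_+;2c)$. Only (O1) and (O2) on the other lenses need proof. Let $i>j$. Then $h\le u_{i-1}$ by \eqref{chain}.
\begin{itemize}
\item If $B_i\subset\Omega_-$, then $h$ is harmonic near $B_i$, and $h\le u_{i-1}\le0$ on $B_i$.
\item If $B_i\subset\Omega_+$, then $h=u_{i-1}=0$ on $B_i$, and $u_{i-1}$ is superharmonic near $B_i$. So $h$ satisfies the super-mean value inequality at the points of $B_i$.
\end{itemize}
The case $i<j$ is symmetric, using $h\ge u_i$.

Now let $\xi$ be arbitrary, and let $B_j\subset\Omega_-$. By Lemma \ref{lem:comp}, $h_\xi$ is comparable with each $h^{j,b}$. So, for every $b$, its zero set in $B_j$ either contains $A^b$ or is contained in $A^b$. This closed set is therefore empty, or equals some $A^b$, or contains $A_j$. In the last case it is all of $B_j$, because $\Omega_\xi$ is connected. The mirror statement holds for lenses in $\Omega_+$. Hence the complement of $\Omega_\xi$ in the Riemann sphere is connected, and $\Omega_\xi$ is simply connected.

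Finally, consider case (a). There $|b-c(b)|\lesssim1$ by \eqref{confest}. So every $\xi$ lies between two values of $2c(b)$, and $\Omega_\xi=G^b$ for some real $b$. By Lemma \ref{lem:sc}, $h_\xi=(\xi-2\Re z_\xi)|\Im z_\xi|$. If $\xi>2c(b)$, then $h_\xi$ takes positive values outside $\Pi$ near the tip, contrary to (O1). If $\xi<2c(b)$, then $h_\xi$ has a local maximum at the tip without being constant nearby, contrary to (O2). So $\xi=2c(b)$. The number $b$ is unique because $h_\xi$ is. \qed

\end{document}
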